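\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\ua}{\underline a}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sep}{\begin{center}$\Diamond$\end{center}}

\title{On the linearization of webs of maximal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{web, abelian relation, linearization, algebraization, rational curve}

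\begin{document}

\begin{abstract}
We find the maximal rank of a $d$-web of codimension $r$ in dimension $m$, for all $m$, $r$ and $d$. For $2\le r\le m-2$ we solve the algebraization problem for webs of maximal rank, which had been done only when $r$ divides $m$. If $m\le 2r$ and $d\ge r+3$, these webs are slices of the web defined by a projective hypersurface. If $m\ge 2r$, they are algebraic as soon as $d>m-r+\lceil m/r\rceil$, and this threshold is optimal; above it they are linearizable, except possibly for two values of $d$. We end with examples and historical remarks.
\end{abstract}

\maketitle

\section{Introduction}

Since Lie's work on surfaces of double translation, the main reason for linearizing a web has been to prove that it is algebraic. The problem, as Blaschke, Chern and Griffiths came to formulate it, has two parts: find the largest possible number of independent abelian relations of a web, and decide whether the webs which attain it come from algebraic geometry.

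For webs of codimension $r$ in dimension $m=rn$, the sharp bound is due to Chern and Griffiths \cite{CG2}. Algebraization is due to Tr\'epreau \cite{T} for $r=1$, $n\ge3$, and to Pirio and Tr\'epreau \cite{PT1,PT2} for $r\ge 2$. The assumption that $r$ divides $m$ is built into this theory, whose models live on Grassmannians. Without it, the only sharp bound we know of for arbitrary webs in general position is Damiano's bound for webs of curves \cite{D}, and we know of no general algebraization theorem. On the side of linearization, Pirio \cite{P1} gave a criterion in codimension one and proposed to extend it to all dimensions and codimensions.

In this article we remove the divisibility assumption. We obtain the sharp bound for every $(m,r)$, and we algebraize the webs of maximal rank whose leaves have dimension and codimension at least two. The Grassmannian models have to be replaced. For $m>2r$ the new models are linear webs on the space of sections of a projective bundle over $\PP^1$. For $m<2r$ they are arbitrary slices of an algebraic web in dimension $2r$. The proof rests on the following principle:
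\begin{quote}
\emph{the abelian relations of a web of maximal rank are the sections of a line bundle on a neighbourhood of a rational curve, and there are so many of them that this neighbourhood can hardly be deformed.}
\end{quote}

\sep

The same point of view produces counterexamples, and these are new even when $r$ divides $m$. They show that the lower bound on the number of foliations in \cite{PT2} is optimal for all $r,n\ge2$, which answers a question asked there. They also show that the one value of $d$ set aside in \cite{PT2} is a true exception for all $r\ge2$, $n\ge3$.

\sep

The results are stated in Section~\ref{S:statements}. Section~\ref{S:nbhd} develops our main tool, a rigidity theorem for neighbourhoods of rational curves. In Section~\ref{S:max} we bound the rank, attach such a neighbourhood to a web of maximal rank, and deduce the main theorem. Section~\ref{S:ex} contains the counterexamples and some remarks on webs of curves. Earlier work, and what we borrow from it, is discussed in Section~\ref{S:hist}.

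\section{Statement of the main results and notation}\label{S:statements}

All objects are complex analytic, and webs are germs. The basic definitions are recalled in \S\ref{S:notation}.

\subsection{The main results and a corollary}

Fix $1\le r<m$ and $d\geq 1$. Put
\[
\delta=\max(r,m-r),\qquad q=d-\delta-2,
\]
and write $\delta=ra+b$ with $0\le b<r$. Let $\ua=(a_1,\dots,a_r)$ consist of $r-b$ entries equal to $a$ followed by $b$ entries equal to $a+1$. We define a vector bundle on $\PP^1$ and an integer:
\[
N=\cO(a_1)\oplus\dots\oplus\cO(a_r),\qquad
\pi=\pi(m,r,d)=\sum_{\alpha\in\N^r}\bigl(q+1-\ua\cdot\alpha\bigr)^+ .
\]
If $m\le 2r$, then $N=\cO(1)^r$ and $\pi=\binom{d-1}{r+1}$.

\begin{theorem}\label{T:bound}
The rank of a $d$-web of codimension $r$ in dimension $m$ is at most $\pi(m,r,d)$. This value is attained for all $m$, $r$ and $d$.
\end{theorem}

Let $X$ be a manifold of dimension $r+1$, let $C\simeq\PP^1$ be a curve in $X$ with normal bundle $N$, and let $Z$ be a hypersurface cutting $C$ transversally at $d$ points. By Kodaira's theorem \cite{K}, the deformations $C_x$ of $C$ are parametrized by a germ of manifold $\cH$ with tangent space $H^0(N)$, of dimension $\max(m,2r)$. The points of $C_x\cap Z$ define $d$ submersions $\kappa_i:\cH\to Z$. Their fibres form the \emph{incidence web} $W(X,C,Z)$. It is \emph{algebraic} if $X$ and $Z$ are projective. Three cases will occur.

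\begin{itemize}
\item If $C$ is a line in $\PP^{r+1}$ and $Z$ has degree $d$, we get the classical web $W_Z$ on the Grassmannian of lines.
\item Let $0\to\cO\to E\to N\to0$ be an extension on $\PP^1$. If $X=\PP(E)$ is the bundle of lines in $E$, $C=\PP(\cO)$ and $Z$ is algebraic, we speak of a \emph{scroll web}. It is a linear web on $\PP H^0(E)$.
\item Give $t$ weight $1$ and $z_j$ weight $a_j$. Let $G(t,z_1,\dots,z_r)$ be a polynomial of weighted degree $d$ such that $G(t,0)$ has $d$ simple roots. On the space of $r$-tuples $p$ of polynomials with $\deg p_j\le a_j$, the roots $t_i$ of $G(t,p(t))$ define a web $W_G$, with first integrals $p\mapsto (t_i,p(t_i))$. This is a scroll web with $E$ split.
\end{itemize}

\begin{theorem}\label{T:main}
Let $2\le r\le m-2$ and $q\ge a_r$. Let $W$ be a $d$-web of codimension $r$ in dimension $m$, of maximal rank $\pi(m,r,d)$.
\begin{enumerate}
\item If $m\le 2r$, then $W$ is equivalent to the restriction of a web $W_Z$ to an $m$-dimensional submanifold of the Grassmannian of lines of $\PP^{r+1}$. Conversely, every such restriction which is a web of codimension $r$ has maximal rank.
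\item If $m\ge 2r$, then $W$ is equivalent to an algebraic incidence web, and its abelian relations are the residues along $Z$ of rational forms on $X$.
\item Suppose that $m>2r$ and that $r$ does not divide $m$. If $a\ge2$, suppose also that $q\notin\{2a-1,2a\}$. Then $W$ is equivalent to a scroll web; in particular it is linearizable. If moreover $a$ divides $q$, or if $q\ge a(a+2)$, then $W$ is equivalent to a web $W_G$. All the webs $W_G$ have maximal rank.
\end{enumerate}
\end{theorem}

The condition $q\ge a_r$ reads $d\ge r+3$ if $m\le2r$, and $d>m-r+\lceil m/r\rceil$ if $m\ge 2r$.

When $m=rn$, statements (1) and (2) are due to Pirio and Tr\'epreau \cite{PT2}. They also prove that $W$ is then equivalent to a Grassmannian web, hence linearizable, provided $n=2$ or $q\ne 2n-3$. For $r=1$, $m\ge3$ and $d\ge2m$, webs of maximal rank are linearizable by \cite{T}. These two results are used only for the following corollary, which combines them with (3).

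\begin{corollary}
Let $m\ge \max(3,2r)$ and $d\ge m-r+\lfloor m/r\rfloor+\lceil m/r\rceil$. Every $d$-web of codimension $r$ and maximal rank in dimension $m$ is linearizable.
\end{corollary}

The restrictions on $q$ in Theorem~\ref{T:main} do not come from the method.

\begin{theorem}\label{T:sharp}
Let $r\ge2$ and $m\ge2r$.
\begin{enumerate}
\item If $0\le q<a_r$, there are webs of maximal rank which are equivalent neither to an algebraic incidence web nor to a Grassmannian web.
\item If $2a_1-a_r\ge2$ and $2a_1-1\le q<a_1+a_r$, there are webs of maximal rank which are equivalent neither to a scroll web nor to a Grassmannian web.
\end{enumerate}
\end{theorem}

Statement (2) covers $q=2n-3$ when $m=rn$, $n\ge3$. It covers both values excluded in Theorem~\ref{T:main}(3) when $a\ge3$.

\subsection{Notation}\label{S:notation}

\begin{tabbing}
aaaaaaaaaaaaa \= \kill
$e$ \> the dimension $m-r$ of the leaves;\\
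$u^+$ \> $\max(u,0)$;\\
$\alpha$ \> an exponent in $\N^r$, with $|\alpha|=\sum\alpha_j$ and $\ua\cdot\alpha=\sum a_j\alpha_j$;\\
$c(\alpha)$ \> the integer $q-\ua\cdot\alpha$;\\
$\rho,\ \chi$ \> the integers with $q=\rho a+\chi$, $0\le\chi<a$;\\
$X_0$ \> the total space of $N$, with coordinates $(t,z_1,\dots,z_r)$;\\
$\cO(k)$ \> the line bundle of degree $k$ on $\PP^1$, or its pull-back to $X_0$ or $\PP(E)$;\\
$K_X$ \> the canonical bundle of $X$.
\end{tabbing}

An index $j$ is \emph{light} if $a_j=a$ and \emph{heavy} if $a_j=a+1$. The \emph{heavy degree} of $\alpha$ is $\ua\cdot\alpha-a|\alpha|$.

A \emph{$d$-web} of codimension $r$ on $M=(\C^m,0)$ is a family of $d$ regular foliations $\mathcal F_i$ of codimension $r$ whose tangent spaces $T_i$ are in general position in the sense of \cite{P1}: any $k$ of them have a sum of dimension $\min(m,ke)$ and an intersection of codimension $\min(m,kr)$. If $r$ divides $m$, this is the condition used in \cite{CG2,PT2}. Incidence webs satisfy it, because $h^0(N(-k))=(h^0(N)-kr)^+$.

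A \emph{normal} of $\mathcal F_i$ is an $r$-form $\Omega_i$ with kernel $T_i$. An \emph{abelian relation} is a $d$-tuple $\omega=(\omega_i)$ of $r$-forms with $\sum\omega_i=0$, each $\omega_i$ being pulled back from the space of leaves of $\mathcal F_i$. The \emph{rank} is the dimension of the space $A$ of abelian relations. Two webs are \emph{equivalent} if a germ of biholomorphism takes one to the other. A web is \emph{linearizable} if it is equivalent to one whose leaves are pieces of affine subspaces.

A \emph{Grassmannian web} is a web on the manifold of $n$-dimensional subspaces of $\C^{n+r}$, each leaf of which consists of the subspaces containing a fixed line.

\section{Neighbourhoods of rational curves}\label{S:nbhd}

In this section $X$ is a germ of $(r+1)$-dimensional manifold along a curve $C\simeq\PP^1$ with normal bundle $N$ and ideal sheaf $I$. Functions, divisors and bundles on $X$ are germs along $C$. If $L$ is a line bundle of degree $k$ on $C$, then $I^lL/I^{l+1}L=S^lN^*(k)$, whence
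\begin{equation}\label{E:h0}
h^0(X,L)\le\sum_{\alpha\in\N^r}(k+1-\ua\cdot\alpha)^+ .
\end{equation}
The same bound holds for formal sections along $C$. In particular, the sections of $\cO(k)$ near the zero section of $X_0$ are exactly the polynomials in $(t,z)$ of weighted degree at most $k$.

\subsection{Incidence webs}

Let $Z$ cut $C$ transversally at $d$ points. The bundle $K_X(Z)$ has degree $q$ on $C$, so for this bundle the right side of \eqref{E:h0} is $\pi$.

\begin{lemma}\label{L:abel}
The map $\Psi\mapsto(\kappa_i^*\operatorname{Res}_Z\Psi)_i$ embeds $H^0(X,K_X(Z))$ in the space of abelian relations of $W(X,C,Z)$. The same holds for the restriction of this web to any submanifold on which the $\kappa_i$ remain submersions.
\end{lemma}

\begin{proof}
Pull $\Psi$ back to the universal curve over $\cH$. On $C_x$ it induces a rational $1$-form with values in $\wedge^rT_x^*\cH$, whose residues are the $\kappa_i^*\operatorname{Res}\Psi$. So their sum is zero. If they all vanish identically, $\Psi$ is a section of $K_X$, hence is zero by \eqref{E:h0}.
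\end{proof}

Thus the webs $W_G$, the webs $W_Z$, and their restrictions have rank at least $\pi$.

\begin{lemma}\label{L:alg}
Suppose that the sections of $K_X(Z)$ embed $X$ in a projective space. Then $X$ is the germ along $C$ of a smooth projective variety on which $Z$ is algebraic and these sections are rational forms.
\end{lemma}

\begin{proof}
Any $r+2$ meromorphic functions on $X$ can be written $s_i/s_0$, where the $s_i$ are sections of one line bundle $L$. By \eqref{E:h0}, $h^0(L^k)=O(k^{r+1})$, so these functions are algebraically dependent. Hence the Zariski closure $\overline X$ of $X$ has dimension $r+1$.

Choose a section $\Psi$ of $K_X(Z)$ which does not vanish on $Z\cap C$, and a nonzero rational $(r+1)$-form $\nu$ on $\overline X$. The function $\Psi/\nu$ is algebraic over $\C(\overline X)$. Let $Y$ be the normalization of $\overline X$ in the field $\C(\overline X)(\Psi/\nu)$. Since $X$ is normal, its inclusion in $\overline X$ lifts to a holomorphic embedding $X\to Y$. This embedding is open, because $Y$ is locally irreducible of dimension $r+1$. On $Y$ all the sections of $K_X(Z)$ are rational forms, and $Z$ is the germ of the polar locus of $\Psi$. It remains to resolve the singularities of $Y$, which are away from $C$.
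\end{proof}

\begin{lemma}\label{L:scroll}
Scroll webs are linear. Any section near $C$ of an algebraic line bundle on $\PP(E)$ is rational.
\end{lemma}

\begin{proof}
The sections of $E$ close to $1\in H^0(\cO)$ define deformations of $C$. Since $H^0(E)/\C=H^0(N)$, this identifies $\cH$ with a germ of $\PP H^0(E)$. Passing through a given point of $\PP(E)$ is a linear condition on a section, which proves the first assertion.

Choose an injection of sheaves $\cO(1)^r\to N$. The extension induced by $E$ splits, so we get an injection $\cO\oplus\cO(1)^r\to E$ which is the identity on $\cO$. It defines a birational map $\PP^{r+1}\dashrightarrow\PP(E)$, regular along a line and mapping this line to $C$. The given section pulls back to a section of some $\cO_{\PP^{r+1}}(k)$ near the line, and such a section is a polynomial by \eqref{E:h0} applied to the line.
\end{proof}

\subsection{A rigidity theorem}

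\begin{definition}
A pair $(X,L)$ is \emph{maximal} if the line bundle $L$ has degree $q$ on $C$ and $h^0(X,L)=\pi$.
\end{definition}

For a maximal pair, counting dimensions shows that every formal section of $L$ converges, and that every section of $L/I^lL$ lifts to a section of $L$. If $q\ge a_r$, the bundles $L|_C$ and $N^*(q)$ are respectively very ample and globally generated, so $L$ embeds $X$ in $\PP^{\pi-1}$.

On $\PP(E)$ we put $L_E=\cO_{\PP(E)}(\rho)\otimes\cO(q)$. If $E$ splits, the germ of $(\PP(E),L_E)$ along $C$ is that of $(X_0,\cO(q))$.

\begin{theorem}\label{T:rigid}
Let $(X,L)$ be maximal, with $q\ge a_r$. Assume that $a=1$, or else that $b>0$ and $q\notin\{2a-1,2a\}$. Then $(X,L)$ is isomorphic to the germ of some $(\PP(E),L_E)$. If $\chi=0$ or $q\ge a(a+2)$, one can take $E$ split.
\end{theorem}

Until \S\ref{S:3a} we leave aside the case $q=3a$, $a\ge3$.

\subsubsection{Comparison of formal neighbourhoods}

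Let $U_0,U_1$ be the standard affine charts of $C$. Over each of these Stein open sets, the formal completion of $(X,L)$ is isomorphic to that of $(X_0,\cO(q))$, by an isomorphism inducing the identity on $C$, $N$ and $\cO(q)$. For $k\ge1$, let $\cG_k$ be the sheaf of formal automorphisms $g$ of $(X_0,\cO(q))$ such that $g-1$ raises the order in $z$ of sections by at least $k$. The formal pair is then given by a gluing map $g\in\cG_1(U_0\cap U_1)$.

The quotient $\g_k=\cG_k/\cG_{k+1}$ is central in $\cG_1/\cG_{k+1}$. It is the sheaf of differential operators of order at most one on $\cO(q)$ which are homogeneous of degree $k$ in $z$. Suppose that the gluing maps $g,g'$ of two pairs $(X,L)$, $(X',L')$ agree modulo $\cG_k$. Their difference defines a class $\xi\in H^1(C,\g_k)$. If $\xi=0$, a change of charts by sections of $\cG_k$ makes them agree modulo $\cG_{k+1}$.

\begin{lemma}\label{L:kill}
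Suppose that $(X,L)$ is maximal and that $s\in H^0(S^lN^*(q))$ is the leading term of a formal section of $L'$. Then $\xi\cdot s=0$ in $H^1(S^{l+k}N^*(q))$.
\end{lemma}

\begin{proof}
The formal section is a pair $(s_0,s_1)$ with $s_1=g's_0$. Then $s_1-gs_0$ has order at least $l+k$, and its term of that order represents $\xi\cdot s$. So $(s_0,s_1)$ defines a section of $L/I^{l+k}L$, and $\xi\cdot s$ is the obstruction to lifting it by one order. It vanishes by maximality.
\end{proof}

\subsubsection{The infinitesimal computation}

\begin{lemma}\label{L:inf}
Let $\xi\in H^1(C,\g_k)$ annihilate $H^0(S^lN^*(q))$ for $l=\rho-1$ and $l=\rho$. If $k\ge2$ or $\chi=0$, then $\xi=0$. If $k=1$, then
\begin{equation}\label{E:theta}
\xi=\theta\cdot\Bigl(\sum_j z_j\partial_{z_j}-\rho\Bigr)\qquad\text{for some }\theta\in H^1(C,N^*).
\end{equation}
\end{lemma}

\begin{proof}
Given an integer $w\ge2$, call $\alpha\in\N^r$ \emph{visible} if $|\alpha|\in\{\rho-1,\rho\}$ and $0\le c(\alpha)\le w-2$. By Serre duality, if $\alpha$ is visible, a class in $H^1(\cO(-w))$ annihilated by $H^0(\cO(c(\alpha)))$ is zero. We first check three facts.
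\begin{enumerate}
\item[(i)] If $w\ge 2a-a_j$, some visible $\alpha$ has $\alpha_j\ge1$.
\item[(ii)] If $w\ge\max(4,a)$, some visible $\alpha$ has $1\le c(\alpha)\le w-3$.
\item[(iii)] If $w\ge a$, an affine function on $\C^r$ vanishing on all visible exponents is a linear combination of $|\alpha|-\rho$ and $c(\alpha)$. The first is needed only if $\chi>0$ and $w<2a$, and the second only if $w=2$.
\end{enumerate}

If $N=\cO(1)^r$ these facts are clear: the exponents with $|\alpha|=\rho$ have $c=0$, and those with $|\alpha|=\rho-1$ have $c=1$. Suppose $b>0$. Let $S(l,u)$ be the set of exponents with $|\alpha|=l$ and heavy degree $u$; on it $c=q-la-u$. Put
\[
(l,u)=\begin{cases}(\rho-1,\min(a,3))&\text{if }\chi=0,\\ (\rho,2)&\text{if }\chi=a-1\ge2,\\ (\rho,1)&\text{otherwise,}\end{cases}
\qquad
S_2=\begin{cases}S(\rho,0)&\text{if }\chi=0,\\ S(\rho-1,1)&\text{if }\chi=a-1\geq 1,\\ S(\rho-1,0)&\text{otherwise.}\end{cases}
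\]
The assumptions on $q$ say that $\rho>\min(a,3)$ if $\chi=0$, and that $\rho\ge2$ if $\chi=a-1\ge1$. So $1\le u\le l$, and $S_2$ is not empty. Let $S_0=S(l,u)$ and $S_1=S(l,u-1)$. On $S_0$ the function $c$ takes a value $c_0$ with $0\le c_0\le(a-3)^+$, and on $S_1$ the value $c_0+1$. On $S_2$ we have $c=0$ if $\chi=0$, and $0\le c\le 2a-2$ in all cases. Hence $S_0$ is visible for $w\ge a-1$, $S_1$ is visible for $w\ge\max(3,a)$, and $S_2$ is visible if $\chi=0$ or $w\ge2a$.

For (i), use $S_0$ if $j$ is heavy, and $S_1$ if $j$ is light and $w\ge3$. If $j$ is light and $w=2$, then $a\le2$. Use $S_2$ if $\chi=0$; otherwise use $S_0=S(\rho,1)$, where $\rho\ge2$. For (ii), use $S_0$ if $c_0\ge1$ and $S_1$ if $c_0=0$. For (iii) with $w\ge3$, note that $S_0\cup S_1$ affinely spans the hyperplane $|\alpha|=l$, which does not meet $S_2$. For (iii) with $w=2$, either $\chi=0$ and $S_0\cup S_2$ spans the hyperplane $c=0$, or $(a,\chi)=(2,1)$ and $S_0$ spans the subspace $\{|\alpha|=\rho,\ c=0\}$.

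\smallskip
Now split $\g_k=\bigoplus\g_\beta$ according to the multidegree $\beta\in\mathbb Z^r$ in $z$. The sheaf $S^lN^*(q)$ is the sum of the $\cO(c(\alpha))z^\alpha$, so each component of $\xi$ satisfies the hypothesis. We may therefore assume $\xi\in H^1(\g_\beta)$. Put $w=\ua\cdot\beta$. There are two kinds of $\beta$.

\emph{First kind: some $\beta_j=-1$.} Then $\g_\beta=\cO(-w)\,z^\gamma\partial_{z_j}$ with $|\gamma|\ge2$, so $w\ge2a-a_j$. If $w\le1$ the group $H^1(\g_\beta)$ is zero. Otherwise $\xi=0$ by (i).

\emph{Second kind: $\beta\in\N^r$.} Then $w\ge ka$, and the sections of $\g_\beta$ are the operators $z^\beta\bigl(\eta\,\partial_t+\theta_0+\sum\theta_jz_j\partial_{z_j}\bigr)$ with coefficients depending on $t$. The symbol $\eta$ gives an exact sequence
\[
0\to\cO(-w)\otimes\mathrm{Aff}\to\g_\beta\to\cO(2-w)\to0 .
\]
Here $\mathrm{Aff}$ is the space of affine functions on $\C^r$, and $\theta\otimes\lambda$ sends $fz^\alpha$ to $\lambda(\alpha)\theta fz^{\alpha+\beta}$. If $w=1$ then $H^1(\g_\beta)=0$, so let $w\ge2$.

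We claim that the symbol of $\xi$ vanishes in $H^1(\cO(2-w))$. This is automatic for $w\le3$. For $w\ge4$, take $\alpha$ as in (ii) and put $c=c(\alpha)$. Let $x,y$ be homogeneous coordinates on $C$. Since $c\ge1$, an operator of order at most one from $\cO(c)$ to $\cO(c-w)$ is uniquely of the form $f\mapsto\eta_1f_x+\eta_2f_y$. So $\xi$, acting on $\cO(c)z^\alpha$, defines a pair $(\eta_1,\eta_2)\in H^1(\cO(1-w))^2$, which determines its symbol. By hypothesis this pair is orthogonal, for Serre duality, to all $(hf_x,hf_y)$ with $\deg f=c$ and $\deg h=w-2-c$. For $f=x^iy^{c-i}$ and $fh=x^py^{p'}$ we have
\[
(hf_x,hf_y)=\bigl(i\,x^{p-1}y^{p'},\ (c-i)\,x^py^{p'-1}\bigr).
\]
When $p,p'\ge1$ at least two values of $i$ are possible, because $1\le c\le w-3$. These pairs therefore span $H^0(\cO(w-3))^2$, and the claim follows.

Thus $\xi$ comes from $H^1(\cO(-w))\otimes\mathrm{Aff}$, and more precisely from an element vanishing at every visible exponent. If $w=2$, the function $c(\alpha)$ contributes nothing, since the corresponding cocycle
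$z^\beta(xy)^{-1}(x\partial_x+y\partial_y)=z^\beta(y^{-1}\partial_x+x^{-1}\partial_y)$
is a coboundary. The lemma now follows from (iii).
\end{proof}

\subsubsection{Proof of Theorem~\ref{T:rigid} in the general case}

Compare $(X,L)$ with $(X_0,\cO(q))$. By Lemma~\ref{L:kill}, the class $\xi\in H^1(\g_1)$ annihilates every $H^0(S^lN^*(q))$. So it has the form \eqref{E:theta}, and $\theta$ annihilates $H^0(S^{\rho-1}N^*(q))$. If $\chi=0$ we take $\theta=0$. If $\chi>0$ and $\rho\ge a+2$, the set $S(\rho-1,\chi+2)$ is not empty and $c=a-2$ on it, which forces $\theta=0$.

Represent $\theta$ by a cocycle, and let $E$ be the extension glued by $(z_0,z)\mapsto(z_0-\theta(z),z)$. The gluing map of $(\PP(E),L_E)$ is
\[
s(z)\longmapsto(1-\theta(z))^\rho\, s\bigl(z/(1-\theta(z))\bigr),
\]
and its class in $H^1(\g_1)$ is $\xi$. This map fixes the sections of degree $\rho$ in $z$. It sends a global section $s$ of degree $\rho-1$ to $s-\theta s$, where $\theta s$ is a coboundary. So every global section of degree $\rho-1$ or $\rho$ is the leading term of a section of $L_E$. By Lemmas~\ref{L:kill} and~\ref{L:inf}, the classes comparing $(X,L)$ with $(\PP(E),L_E)$ vanish successively for $k=2,3,\dots$. The two pairs are therefore formally isomorphic.

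Since $H^0(S^lN^*(q))=0$ for $l>\rho$, the formal sections of $L_E$ inject into $H^0(L_E/I^{\rho+1}L_E)=H^0(C,S^\rho E^*(q))$. Hence they are all global sections. The formal isomorphism thus identifies $H^0(X,L)$ with $H^0(\PP(E),L_E)$. These spaces embed the two germs in the same projective space, with the same formal completion along the image of $C$. So the images coincide, and the pairs are analytically isomorphic.

\subsubsection{The case $q=3a$}\label{S:3a}

We show by induction on $a\ge2$ that a maximal pair with $b>0$ and $q=3a$ is isomorphic to $(X_0,\cO(q))$. The case $a=2$ has just been treated, so let $a\ge3$. There is at most one retraction $X\to C$, because $H^0(T_C\otimes S^kN^*)=0$ for $k\ge1$.

Blow up a point $p\in C$, with exceptional divisor $\Delta$. The strict transform of $C$ has normal bundle $N(-1)$, and $L(-3\Delta)$ has degree $3a-3$ on it. For this new pair, $c(\alpha)$ is replaced by $c(\alpha)-3+|\alpha|$, which is nonnegative for $|\alpha|\le2$ and negative for $|\alpha|\ge4$. So the bound \eqref{E:h0} drops by $\sum_{|\alpha|\le2}(3-|\alpha|)$. This is the dimension of the space of $2$-jets at $p$. Hence the new pair is maximal, and all its sections come from $H^0(X,L)$.

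By induction the new pair is split. Let $(t,z)$ be its coordinates, with $t=0$ over $p$, and let $s\in H^0(X,L)$ correspond to the polynomial $1$. Then $t$ and the $z_j$ are meromorphic functions on $X$, and
\begin{equation}\label{E:mon}
s\,t^iz^\alpha\in H^0(X,L)\qquad\text{whenever } i\ge 0 \text{ and } i+\ua\cdot\alpha-|\alpha|\le3a-3 .
\end{equation}
Let $D_0,D_\infty$ be the divisors of zeros and poles of $t$. We have $(3a-3)D_\infty\le\dv(s)$ and $(3a-3)D_0\le\dv(st^{3a-3})$. Neither section vanishes identically on $C$, and $3a<2(3a-3)$. So $D_0$ and $D_\infty$ have degree at most one on $C$. As $t|_C$ is a coordinate, $t$ is holomorphic as a map to $\PP^1$ and defines the retraction $X\to C$.

Write $\dv(s)=(3a-3)D_\infty+D$, so that $D$ cuts $3p$ on $C$. The section $sz_1^3$ has order three along $C$. Its leading term is a nonzero section of $S^3N^*(3a)$, a sum of line bundles of degree $\le0$, so it vanishes nowhere. Hence $sz_1^3$ vanishes on no component of $D$. All the multiplicities of $D$ are then divisible by $3$: we have $D=3D_p$, with $D_p$ of degree one on $C$.

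Repeat this at another point $p'$. The retraction is the same, so $3D_p$ and $3D_{p'}$ are linearly equivalent. A function with divisor $3D_p-3D_{p'}$ has a cube root on a simply connected neighbourhood of $C$, and this root again defines a retraction. By uniqueness $D_p=D_0$. Thus $\dv(s)=3D_0+(3a-3)D_\infty$ and $L=t^*\cO(3a)$.

By \eqref{E:mon}, the sections $sz_j^2$ and $st^{3a-2-a_j}z_j$ are holomorphic. So the polar divisor of $z_j$ is at most $D_0+(a_j-1)D_\infty$, and $tz_j$ is a section of $t^*\cO(a_j)$ vanishing on $C$. These sections define a map $X\to X_0$ over $\PP^1$. Its normal derivative $N\to N$ is generically invertible, hence invertible. The map is an isomorphism of germs, and Theorem~\ref{T:rigid} is proved. \qed

\section{Webs of maximal rank}\label{S:max}

Let $T$ be the tangent space of $M$ at a point, and let $T_i$ and $\Omega_i$ be the tangent spaces and normals of the web there.

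\subsection{The bound on the rank}

Let $V$ have dimension $s+n$. Call a finite family of $s$-dimensional subspaces $\Pi_i\subset V$ \emph{free} if any $k$ of them span a subspace of dimension $\min(ks,s+n)$. We shall apply this notion to
\begin{equation}\label{E:dual}
(V,\Pi_i)=(T^*,T_i^\perp)\ \text{ if } e\ge r,\qquad (V,\Pi_i)=(T,T_i)\ \text{ if } e<r.
\end{equation}
In both cases $n=\delta\ge s$, and the Pl\"ucker vectors of the $\Pi_i$ are identified with the normals. We denote Pl\"ucker vectors by $\Omega_i$ in general.

\begin{lemma}\label{L:free}
Let $(\Pi_i)$ be free. If $n\ge1$ and $p\in\Pi_1$ is general, the images in $V/\C p$ of the $\Pi_i$, $i\ne1$, form a free family of $s$-dimensional subspaces. Any $n+1$ or fewer of the $\Omega_i$ are linearly independent.
\end{lemma}

\begin{proof}
A sum of some of the $\Pi_i$, $i\neq 1$, either equals $V$ or does not contain $\Pi_1$. In the second case it does not contain $p$. This gives the first assertion. The second follows by induction on $n$, since the projection kills $\Omega_1$; the case $n=0$ is trivial.
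\end{proof}

Let $A_k$ be the space of $d$-tuples $(f_i)$, with $f_i$ a homogeneous polynomial of degree $k$ on $T/T_i$, such that $\sum f_i\Omega_i=0$.

\begin{proposition}\label{P:Ak}
One has $\dim A_k\le\sum_{|\alpha|=k}(q+1-\ua\cdot\alpha)^+$.
\end{proposition}

\begin{proof}
For $l\le d$, let $B_l$ be the space of components $f_l$ of the elements of $A_k$ with $f_i=0$ for $i>l$. Put $\mu=l-\delta-1$. Since $\dim A_k=\sum_l\dim B_l$, it suffices to prove
\begin{equation}\label{E:Bl}
\dim B_l\le\#\{\alpha:\ |\alpha|=k,\ \ua\cdot\alpha<\mu\}.
\end{equation}
A derivation $\partial_v$ with $v\in T_i$ kills $f_i$. By Lemma~\ref{L:free}, we deduce:
\begin{quote}
$(*)$ a product of derivations $\partial_v$ kills $B_l$ as soon as at least $\mu$ of the spaces $T_1,\dots,T_{l-1}$ contain one of the vectors $v$.
\end{quote}
In particular $B_l=0$ if $\mu\le0$.

Suppose $e<r$. We must show that $B_l=0$ if $k\ge \mu$. Any $r$ of the spaces $T_1,\dots,T_{l-1}$ span $T/T_l$, and $l-1=\mu+r$. So a nonzero polynomial of degree $k\ge\mu$ on $T/T_l$ can be differentiated $\mu$ times, in directions taken from distinct $T_i$, without becoming zero. By $(*)$ it is not in $B_l$.

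Suppose $e\ge r$, so that $m=(a+1)r+b$. For $J\subset\{1,\dots,l-1\}$, the image of $\bigcap_{i\in J}T_i$ in $T/T_l$ is everything if $|J|\le a$, and has dimension $b$ if $|J|=a+1$. If $\mu\le ka$, we cover $\mu$ indices by $k$ sets of size at most $a$, and $(*)$ gives $B_l=0$. If $\mu>ka_r$, then \eqref{E:Bl} is trivial.

In the remaining case put $u=\mu-ka$, so that $1\le u\le k$. Choose disjoint sets $J$, $u$ of size $a+1$ and $k-u$ of size $a$. By $(*)$, $B_l$ is orthogonal to $V_1\cdots V_u\cdot S^{k-u}(T/T_l)$ for certain $b$-dimensional subspaces $V_i$ of $T/T_l$. Take a basis $(\epsilon_j)$ of $T/T_l$ whose light vectors span a complement of every $V_i$. Each $V_i$ then contains each heavy $\epsilon_j$, up to adding light vectors. So, modulo the orthogonal of $B_l$, a monomial $\epsilon^\alpha$ of heavy degree at least $u$ is a combination of monomials of smaller heavy degree. The dual of $B_l$ is thus spanned by the monomials of heavy degree less than $u$, which is \eqref{E:Bl}.
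\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bound}]
The leading term of an abelian relation of order $k$ belongs to $A_k$. Hence $\dim A\le\sum\dim A_k\le\pi$.

For $m\ge2r$ the webs $W_G$ attain the bound, by Lemma~\ref{L:abel}. For $m<2r$, let $F$ be the bundle on $\PP^1$ of rank $e$ and degree $r$ which is \emph{balanced}, meaning that the degrees of its summands differ by at most one. Put $T=H^0(F)^*$. The fibres of $F^*\subset T\otimes\cO$ are in general position, and the quotient bundle is $\cO(1)^r=N$. So $T$ is an $m$-dimensional subspace of $H^0(N)$, on which $W_G$ restricts to a web of codimension $r$. Lemma~\ref{L:abel} applies again.
\end{proof}

For a web of maximal rank, all these inequalities are equalities at every point near the origin. So every element of $A_k$ is the leading term of an abelian relation. Moreover, if $q\ge0$ then $\dim A_0=q+1$: the normals span a space of dimension exactly $\delta+1$.

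\subsection{The normals}

We need an analogue of Castelnuovo's lemma.

\begin{lemma}\label{L:cast}
Let $\Pi_1,\dots,\Pi_{n+3}$ be free, and suppose that $\sum\Omega_i=\sum t_i\Omega_i=0$ for distinct $t_i\in\C$. Then
\[
t\longmapsto \Omega(t)=\sum_i\frac{\Omega_i}{t-t_i}
\]
parametrizes a rational normal curve of degree $n$ through the points $[\Omega_i]$, and this curve lies in the Grassmannian.
\end{lemma}

\begin{proof}
The product of $\Omega(t)$ by $\prod(t-t_i)$ is a polynomial of degree at most $n$, whose value at $t_i$ is a nonzero multiple of $\Omega_i$. By Lemma~\ref{L:free} its $n+1$ coefficients are independent. This gives the first assertion, and shows that $\Omega(t)\ne0$.

We prove by induction on $n$ that $\Omega=\Omega(t)$ is decomposable for $t\ne t_i$. For $n\le1$ every $s$-vector is decomposable. For $n=2$ the curve is a conic with five points on the Grassmannian, so all the Pl\"ucker quadrics vanish on it.

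Let $n\ge3$. The set $S$ of those $p\in V$ for which $p\wedge\Omega$ is decomposable (or zero) is defined by quadratic forms. It contains each $\Pi_i$, by Lemma~\ref{L:free} and induction. Take general $p\in\Pi_i$ and $p'\in\Pi_j$, with $i\ne j$. Projecting twice, we find $p\wedge p'\wedge\Omega\ne0$. This decomposable vector defines a subspace $V'$ of dimension $s+2$, and both $p\wedge\Omega$ and $p'\wedge\Omega$ lie in $\wedge^{s+1}V'$. Their sum is then decomposable, so $p+p'\in S$. Hence the polar forms of our quadratic forms vanish on every $\Pi_i\times\Pi_j$. As the $\Pi_i$ span $V$, we get $S=V$.

So $V\wedge\Omega$ is a linear space of decomposable vectors. By the classical description of the linear subspaces of a Grassmannian, the corresponding subspaces of $V$ either all lie in one subspace of dimension $s+2$, or all contain one subspace of dimension $s$. The first case is impossible, since the subspace of $p\wedge\Omega$ contains $p$ and $\dim V\ge s+3$. In the second case $\dim(V\wedge\Omega)\le n$. The kernel of $p\mapsto p\wedge\Omega$ then has dimension at least $s$, so $\Omega$ is decomposable.
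\end{proof}

\begin{lemma}\label{L:hankel}
Let $F$ be an ample bundle of rank $s\ge2$ and degree $n$ on $\PP^1$, and let $0\ne\lambda\in H^0(\cO(n))^*$. The $s$-form $\lambda\circ\det$ on $H^0(F)$ is decomposable if and only if $\lambda$ is an evaluation at a point.
\end{lemma}

\begin{proof}
Write $F=\bigoplus\cO(n_j)$, with $1\le n_j\le n-1$. The codimension of the kernel of $\lambda\circ\det$ is the sum over $j$ of the ranks of the pairings $(f,g)\mapsto\lambda(fg)$ on $H^0(\cO(n_j))\times H^0(\cO(n-n_j))$. The form is decomposable exactly when this codimension is $s$, that is, when all these ranks equal one. A Hankel matrix with at least two rows and two columns has rank one exactly when $\lambda$ is an evaluation.
\end{proof}

\begin{proposition}\label{P:normals}
Let $r,e\ge2$ and $d\ge\delta+3$. Suppose that the normals span a space of dimension $\delta+1$. Then they lie on a rational normal curve of degree $\delta$ consisting of decomposable forms. The kernels of these forms define an exact sequence on $\PP^1$
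\[
0\to\cT\to T\otimes\cO\to N\to0,
\]
in which the summands of $\cT^*$ have degree at most $\delta-1$. The map $T\to H^0(N)$ is injective, and bijective if $m\ge2r$.
\end{proposition}

\begin{proof}
Use \eqref{E:dual}. The relations among $\Omega_1,\dots,\Omega_{n+3}$ form a plane, and a nonzero relation has at most one zero coefficient. After rescaling the $\Omega_i$, we are thus in the situation of Lemma~\ref{L:cast}. Its curve defines a quotient $V^*\otimes\cO\to F$ of rank $s$ and degree $n$. The map $V^*\to H^0(F)$ is injective because the $\Pi_i$ span $V$, so it is bijective. Freeness gives $h^0(F(-k))=(n+s-ks)^+$ for $0\le k\le n+1$. Hence $F$ is balanced, and it is ample because $n\ge s$. The remaining $\Omega_i$ lie in the span of the curve, so they lie on the curve by Lemma~\ref{L:hankel}.

The kernel of $H^0(F)\otimes\cO\to F$ is $\cO(-1)^n$. If $e\ge r$, we get $F=N$ and $\cT^*=\cO(1)^e$. If $e<r$, we get $\cT^*=F$, and the quotient is $\cO(1)^r=N$. In both cases $\cT^*$ is ample, of rank at least two and of degree $\delta$. This gives the bound on its summands and the injectivity of $T\to H^0(N)$.
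\end{proof}

\subsection{The Blaschke variety and a converse of Abel's theorem}\label{S:blaschke}

Let $W$ satisfy the hypotheses of Theorem~\ref{T:main}. Proposition~\ref{P:normals} applies at every $x\in M$, and its construction is holomorphic in $x$. We obtain an $r$-form $\Omega(x,t)$ on $M$, polynomial of degree $\delta$ in $t$, and functions $t_i(x)$ such that $\Omega(x,t_i)$ is a normal of $\mathcal F_i$. We may take the $t_i$ finite. Put $P=\prod_{i=1}^d(t-t_i)$.

The linear relations among the $\Omega(x,t_i)$ are those with coefficients $f(t_i)/P'(t_i)$, where $\deg f\le q$. So each $\omega\in A$ determines a polynomial $f_\omega(x,t)$, of degree at most $q$ in $t$, such that
\begin{equation}\label{E:f}
\frac{f_\omega\,\Omega}{P}=\sum_{i=1}^d\frac{\omega_i}{t-t_i}.
\end{equation}
By maximality, for each $x$ the $f_\omega(x,\cdot)$ fill $H^0(\cO(q))$. Hence the map
\[
\phi:M\times\PP^1\to\PP(A^*),\qquad(x,t)\mapsto[\omega\mapsto f_\omega(x,t)],
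\]
is holomorphic and embeds $\{x\}\times\PP^1$ as a rational normal curve $C_x$ of degree $q$. The point $\kappa_i(x)=\phi(x,t_i(x))=[\omega\mapsto\omega_i(x)]$ is constant along the leaves of $\mathcal F_i$.

\begin{proposition}\label{P:X}
The image of $\phi$ is a germ $X$ of $(r+1)$-dimensional manifold along $C=C_0$, in which $C$ has normal bundle $N$. The images of the $\kappa_i$ form a hypersurface $Z$ cutting $C$ transversally at $d$ points. The map $x\mapsto C_x$ is an embedding $M\to\cH$, and it pulls $W(X,C,Z)$ back to $W$.
\end{proposition}

\begin{proof}
Fix $x$. The differential of $\phi$ induces a map from $T\otimes\cO$ to the normal bundle of $C_x$ in $\PP(A^*)$, which is $\cO(q+2)^{q-1}\oplus\cO(q)^{\pi-1-q}$. Its restriction to $\cT$ vanishes at the $d$ points $t_i$, because $\kappa_i$ is constant on the leaves of $\mathcal F_i$. But the entries of this restriction have degree at most $(\delta-1)+(q+2)=d-1$. So it is zero.

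Conversely, let $v\in T$, with image $(v_1,\dots,v_r)\in H^0(N)$, and suppose that $v_j(\tau)\ne0$ for some $j$ and some $\tau\in\PP^1$. Since $q\ge a_j$, there is a section $g$ of $\cO(q-a_j)$ with $g(\tau)\neq0$. The linear forms $u\mapsto g(t_i)u_j(t_i)/P'(t_i)$ on $T/T_i$ form an element of $A_1$. It is the leading term at $x$ of some $\omega\in A$. Then $f_\omega(x,\cdot)=0$ and $\partial_vf_\omega(x,\cdot)=gv_j$. So $d\phi(v)$ is not tangent to $C_x$ at $\tau$.

Thus $\phi$ has constant rank $r+1$. As it embeds the compact curve $\{0\}\times\PP^1$, its image is a germ of submanifold along $C$, with normal bundle $(T\otimes\cO)/\cT=N$. The same computation shows that $d\kappa_i$ has kernel $T_i$ and image transverse to $C_x$. Finally, the differential of $x\mapsto C_x$ is the injection $T\to H^0(N)$.
\end{proof}

\begin{proposition}\label{P:converse}
Every abelian relation of $W$ is the residue of a section of $K_X(Z)$. In particular, the pair $(X,K_X(Z))$ is maximal.
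\end{proposition}

\begin{proof}
Put $\Sigma_i=\{t=t_i(x)\}$, so that $\phi^{-1}(Z)=\bigcup\Sigma_i$. A local generator of $\phi^*K_X$ is a decomposable $(r+1)$-form with kernel $\ker d\phi$. Since $\partial_t\notin\ker d\phi$, its contraction with $\partial_t$ is a nonzero multiple of $\Omega(x,t)$. So for $\omega\in A$ there is a unique meromorphic section $\Psi$ of $\phi^*K_X$ such that
\[
i_{\partial_t}\Psi=f_\omega\,\Omega/P .
\]
It has at most simple poles along the $\Sigma_i$. It is regular at $t=\infty$, because $q+\delta=d-2$. We must show that $\Psi$ descends to $X$.

Consider the closed form
\[
\Theta=\sum_i d\log(t-t_i)\wedge\omega_i .
\]
It is regular at $t=\infty$, since $\sum\omega_i=0$. By \eqref{E:f}, $i_{\partial_t}\Theta=i_{\partial_t}\Psi$. At a point of $\Sigma_i$, the space $\ker d\phi$ is tangent to $\Sigma_i$ and projects onto $T_i$. So the value of $(t-t_i)\Theta$ there, which is $d(t-t_i)\wedge\omega_i$, belongs to $\phi^*K_X$. It has the same contraction with $\partial_t$ as the value of $(t-t_i)\Psi$, so the two are equal.

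Hence $\Psi-\Theta$ is holomorphic on $M\times\PP^1$ and contains no $dt$. It is therefore the pull-back of a form on $M$, and $i_{\partial_t}d\Psi=0$. Write locally $\Psi=h\,\phi^*\nu$, with $\nu$ a volume form on $X$. Wherever $d\Psi=dh\wedge\phi^*\nu$ is nonzero, its kernel is contained in $\ker d\phi$, which does not contain $\partial_t$. So $d\Psi=0$. Thus $h$ is locally constant on the fibres of $\phi$, and $\Psi$ descends to a section of $K_X(Z)$. Its residues are those of $\Theta$, namely the $\omega_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

Put $L=K_X(Z)$. The pair $(X,L)$ is maximal and $q\ge a_r$, so $L$ embeds $X$. If $m\ge2r$, the embedding $M\to\cH$ is an isomorphism, and (2) follows from Lemma~\ref{L:alg} and Proposition~\ref{P:converse}.

In cases (1) and (3), Theorem~\ref{T:rigid} identifies $(X,L)$ with the germ of some $(\PP(E),L_E)$. Then $Z$ is the divisor of a section of the algebraic bundle $L_E\otimes K_{\PP(E)}^{-1}$. By Lemma~\ref{L:scroll} it is algebraic, and $W(X,C,Z)$ is a scroll web. When $E$ splits, this bundle restricts to $\cO(d)$ on $X_0$, so $Z$ is defined by a polynomial $G$ of weighted degree $d$. This proves the direct part of (3).

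In case (1) we have $N=\cO(1)^r$. So $E$ splits, $X$ is a neighbourhood of a line in $\PP^{r+1}$, $\cH$ is a germ of the Grassmannian of lines, and $G$ defines a hypersurface of degree $d$.

The converse statements follow from Lemma~\ref{L:abel} and Theorem~\ref{T:bound}. \qed

\section{Examples and complements}\label{S:ex}

\subsection{Recovering the neighbourhood from the web}

In this subsection and the next, $r\ge2$, $m\ge2r$ and $q\ge0$.

\begin{lemma}\label{L:unique}
The web $W(X,C,Z)$ determines the germ of $X$ along $C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:hankel}, the curve $C_x$ is identified with the set of decomposable forms in the projective span of the normals at $x$. So the web determines the universal curve over $\cH$, its $d$ sections $\Sigma_i$ and the bundle $\cT$. The kernel of the differential of the evaluation map to $X$ is a lift of $\cT$, tangent to the $\Sigma_i$. On a fibre, two such lifts differ by a section of $\cT^*\otimes T_{\PP^1}=\cO(3)^e$ vanishing at $d\ge4$ points. So they agree, and the web determines the fibres of the evaluation map.
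\end{proof}

\begin{lemma}\label{L:H}
Suppose that $W(X,C,Z)$ is equivalent to a scroll web or to a Grassmannian web. Then for every surjection $N\to\cO(a_r)$, with kernel $N'$, there is a smooth hypersurface of $X$ containing $C$, in which $C$ has normal bundle $N'$.
\end{lemma}

\begin{proof}
In the first case $X$ is a germ of $\PP(E)$, by Lemma~\ref{L:unique}. Take the projectivized kernel of $E\to\cO(a_r)$.

In the second case $N=\cO(n-1)^r$, and the tangent space at $x$ is both $H^0(N_{C_x})$ and $\operatorname{Hom}(x,\C^{n+r}/x)$. Since $d\ge n+1$, the algebra of its endomorphisms preserving every $T_i$ is $\operatorname{End}(N_{C_x})$ in the first description and $\operatorname{End}(\C^{n+r}/x)$ in the second. Taking images of elements of rank $r-1$, we see that the subspaces of the form $H^0(N')$ are exactly the subspaces $\operatorname{Hom}(x,H/x)$, with $H$ a hyperplane containing $x$. Let $H$ correspond to the given $N'$ at the origin. On the family of curves $C_x$ with $x\subset H$, the evaluation map has constant rank $r$. Its image is the required hypersurface.
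\end{proof}

\subsection{Examples of maximal rank: proof of Theorem~\ref{T:sharp}}

Let
\[
h(t,z_1)=\sum_{k\ge2}\ \sum_{a_r-ka_1<j<0}c_{k,j}\,t^jz_1^k
\]
be a nonzero series converging on $\C^*\times\C$. Glue two copies of $\C\times\C^r$ by
\[
t'=1/t,\qquad z_j'=t^{-a_j}z_j\quad(j<r),\qquad z_r'=t^{-a_r}\bigl(z_r+h(t,z_1)\bigr).
\]
We obtain a manifold $X_h$ in which $C=\{z=0\}$ has normal bundle $N$. Let $P(t)$ be a polynomial of degree $d$ with simple roots, and let $W_h$ be the incidence web defined by $Z=\{P=0\}$.

A hypersurface containing $C$ and tangent along it to $\{z_r=0\}$ would be a graph $z_r=g$, $z'_r=g'$ in the two charts, with $g+h=t^{a_r}g'$. Comparing the coefficients of $t^jz_1^k$ for $a_r-ka_1<j<0$ gives $h=0$. By Lemma~\ref{L:H}, $W_h$ is equivalent neither to a scroll web nor to a Grassmannian web.

The form $Q\,dt\wedge dz_1\wedge\dots\wedge dz_r/P$ is a section of $K_{X_h}(Z)$ when $Q$ is holomorphic in the first chart and $t^{-q}Q$ in the second. This holds for the monomials $t^iz^\alpha$ with $\alpha_r=0$ and $0\le i\le c(\alpha)$.

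\smallskip\noindent\emph{Proof of} (2). Take $h=z_1^2/t$, which is allowed since $2a_1-a_r\ge2$. As $q<a_1+a_r$, the only exponent with $\alpha_r\ge1$ and $c(\alpha)\ge0$ is that of $z_r$. As $q\ge2a_1-1$, the $q-a_r+1$ polynomials
\[
z_r,\qquad t^iz_r+t^{i-1}z_1^2\quad(1\le i\le q-a_r)
\]
are also admissible values of $Q$. This gives $\pi$ independent sections in all, and $W_h$ has maximal rank by Lemma~\ref{L:abel}.

\smallskip\noindent\emph{Proof of} (1). If $q<a_r$, the monomials above already give $\pi$ sections, so every $W_h$ has maximal rank. Choose the $c_{k,j}$ algebraically independent over $\mathbb Q$, with $|c_{k,j}|\le1/k!$. Let $c_k\in\C^{n_k}$ be the vector $(c_{k,j})_j$; note that $n_k\to\infty$. Let $C^{(k)}_h$ be the projective scheme defined by $I^{k+1}$ in $X_h$. It depends only on $c_2,\dots,c_k$.

Let $\Gamma_k\subset\C^{n_k}$ be the constructible set of vectors which, when substituted for $c_k$, give a scheme isomorphic to $C_h^{(k)}$. Such an isomorphism induces an automorphism of $C_h^{(k-1)}$, and this automorphism determines the vector. Indeed, if $C^{(k)}_{h'}\simeq C^{(k)}_{h''}$ by a map inducing the identity on $C_h^{(k-1)}$, then the part of degree $k$ of $(h'-h'')\partial_{z_r}$ is a coboundary in $T_{X_h}|_C\otimes S^kN^*$, hence is zero. Therefore
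\[
\dim\Gamma_k\le\dim\operatorname{Aut}\bigl(C_h^{(k-1)}\bigr)\le\sum_{l\ge0}h^0\bigl((T_C\oplus N)\otimes S^lN^*\bigr),
\]
and the right side is finite and independent of $k$.

Suppose that $W_h$ is equivalent to an algebraic incidence web. By Lemma~\ref{L:unique}, the germ of $X_h$ along $C$ is that of a projective variety along a curve. Both are defined over a finitely generated field $F_0\subset\C$. For large $k$, the coordinates of $c_k$ are algebraically independent over $F_1=F_0(c_2,\dots,c_{k-1})$. So the conjugates of $c_k$ under $\operatorname{Aut}(\C/F_1)$ are Zariski dense in $\C^{n_k}$. They all lie in $\Gamma_k$, because $C_h^{(k)}$ is isomorphic to a scheme defined over $F_0$. This contradicts the bound on $\dim\Gamma_k$. \qed

\subsection{Remarks on webs of curves and on projective connections}

The hypothesis $e\ge2$ was used twice: to put all the normals on one rational normal curve, and in the degree count of Proposition~\ref{P:X}. Neither use is needed if $e=1$ and $d=m+2$. There are then only $\delta+3$ normals, and $C_x$ is a line, so the entries in the degree count have degree $\delta+1<d$. Hence Theorem~\ref{T:main}(1) also holds for $(m+2)$-webs of curves. For $m=2$ this is Lie's theorem.

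For $m\ge3$ and $d\ge m+3$ it fails for curves. Take $d$ constant vector fields $v_i$ in general position. An element of $A_k$ is a homogeneous polynomial map $(f_i)$, with values in the space of relations among the $v_i$, such that $\partial_{v_i}f_i=0$ for all $i$. These $d$ equations have sum zero, so
\[
\dim A_k\ge\tbinom{m+k-1}{k}(d-m)-\tbinom{m+k-2}{k-1}(d-1)=\tbinom{m+k-2}{k}(d-m-k).
\]
The web therefore has maximal rank. But general directions $v_i$ do not lie on a rational curve of degree at most $m-1$, as those of a restriction of $W_Z$ do. We do not classify the webs of curves of maximal rank, nor the algebraic webs which occur for the excluded values of $q$.

Finally, the linearization criterion of \cite{P1} rests on the uniqueness of a projective connection for which all the leaves are totally geodesic. For the webs $W_G$ with $r\ge2$ this uniqueness fails, however large $d$ is. If $B\in\operatorname{End}(N)$ and $\lambda$ is a $1$-form, adding $(v,v')\mapsto\lambda(v)Bv'+\lambda(v')Bv$ to the flat connection keeps the leaves totally geodesic. This is why the linearization is found here on $X$ rather than on $M$.

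\section{Some historical remarks}\label{S:hist}

The maps $\kappa_i$ of \S\ref{S:blaschke} go back to Poincar\'e's proof of Lie's theorem. Blaschke, Howe and Bol made them into a method, and Bol used the curves $C_x$ to algebraize webs of surfaces in dimension three; see \cite{BB}. Chern and Griffiths \cite{CG1} extended this to codimension one in any dimension $m\geq 3$ under an additional hypothesis, which Tr\'epreau removed \cite{T}. In the plane algebraization fails: Bol found a non-linearizable $5$-web of maximal rank, and there are such $d$-webs for all $d\ge5$ \cite{MPP}.

The problem in higher codimension was posed in \cite{CG2}, for $m=rn$. It was studied by Goldberg \cite{Go}, Little \cite{Li} and H\'enaut \cite{He}, and solved by Pirio and Tr\'epreau \cite{PT2}. We follow their general plan, which is to study the normals and then to construct the Blaschke variety. Statements like Proposition~\ref{P:normals} for $m=rn$ are in \cite{Li,PT2}. Pirio and Tr\'epreau then use their classification \cite{PT1} of the extremal varieties in which $n$ general points lie on a rational normal curve of given degree. Theorem~\ref{T:rigid} takes the place of that classification, and the blow-up in \S\ref{S:3a} is a local form of their osculating projections.

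According to \cite{PT2}, the only known counterexamples with $0\le q<n-1$ had $r=2$ and $q=0$; Goldberg's $4$-webs are among them. For $q=2n-3$, algebraic webs of maximal rank which are not Grassmannian were constructed by Pirio \cite{P2} for certain values of $(r,n)$.

For webs of curves, Theorem~\ref{T:bound} is Damiano's bound \cite{D}; see \cite{P3} for a recent study of these webs. In arbitrary codimension, Lehmann \cite{Le} has bounded the rank of the webs he calls ordinary, which satisfy a different genericity condition.

The comparison of neighbourhoods order by order, and the fact that neighbourhoods with positive normal bundle have infinitely many moduli, are classical; see Griffiths \cite{Gr}. The dimension count in Lemma~\ref{L:alg} is Siegel's argument, applied to ample normal bundles as in \cite{Ha}.

\end{document}
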